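\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,epigraph}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cs}{($\mathfrak{S}$)}
\newcommand{\cu}{($\mathfrak{U}$)}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{Smoothness of Sub-Riemannian Geodesics is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\epigraph{\it Wir m\"ussen wissen. Wir werden wissen.}{\it David Hilbert}

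\begin{abstract}
Sub-Riemannian geodesics are smooth for many structures and are now known to be non-smooth for some. We prove that no algorithm can tell the two kinds of structures apart. To every Diophantine equation we assign a polynomial structure in which all geodesics are analytic if the equation has a solution, and some geodesic is not $C^2$ if it has none. The construction also gives (i) a one-parameter family in which smoothness depends on the arithmetic of the parameter, (ii) undecidability of the optimality of an abnormal extremal, (iii) undecidability of small-time local controllability, and (iv) negative answers to Agrachev's questions on recognizing local controllability in finitely many differentiations.
\end{abstract}

\section{Introduction}

A normal sub-Riemannian geodesic is the projection of a trajectory of a Hamiltonian system, and it is as regular as the structure. A strictly abnormal geodesic need not obey any such system. Two questions about these curves have accompanied the theory for more than thirty years: which abnormal extremals are geodesics, and how smooth are those that are?

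Many partial answers are known. The Goh condition excludes strictly abnormal geodesics in step two and for medium-fat distributions~\cite{AS}, and generic structures of rank at least three have none~\cite{CJT}. Optimality conditions of second and higher order have been developed in~\cite{LS,AS,BMS}. Hakavuori and Le Donne~\cite{HL} ruled out corners, which led to $C^1$ regularity in rank two and step at most four~\cite{BCJPS} and for analytic structures in dimension three~\cite{BFPR}. Without any restriction on the rank or the step, Lokutsievskiy and Zelikin~\cite{LZ} proved that the velocity of a geodesic is $L_p$-H\"older continuous for every $p<\infty$.

In 2025, Chitour, Jean, Monti, Rifford, Sacchelli, Sigalotti, and Socionovo~\cite{CJMRSSS} found a shortest path that is not $C^3$. A singularity at an interior point was obtained in~\cite{RSS}, and Cavallucci, Le Donne, and Nicolussi Golo~\cite{CLN} constructed a shortest path that is not $C^2$. All these examples are given by explicit polynomial vector fields.

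The smoothness problem has thus become a problem of classification. One would like a criterion, necessary and sufficient, which says from the vector fields whether all geodesics are smooth. We show that no effective criterion exists.

\begin{theorem}\label{thm:face}
There is no algorithm that, given a sub-Riemannian structure with an orthonormal frame of polynomial vector fields with rational coefficients, decides whether all its geodesics are smooth. The same is true with ``$C^2$'' or ``analytic'' in place of ``smooth'', and for the question whether a strictly abnormal shortest path exists.
\end{theorem}

Theorem~\ref{thm:face} follows from an explicit construction, stated as Theorem~\ref{thm:main} in Section~\ref{sec:main}. Its consequences are collected in Section~\ref{sec:cor}. They concern
\begin{itemize}
\item a polynomial family of structures whose geodesics are all analytic for a dense set of parameters, while a non-smooth geodesic exists for almost every parameter;
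\item other regularity classes, each of which either contains all Carnot geodesics or leads to an undecidable problem;
\item the impossibility of a complete effective system of optimality conditions for abnormal extremals;
\item small-time local controllability, which turns out to be neither decidable nor determined by a finite jet.
\end{itemize}
The last item answers two questions of Agrachev~\cite{Agr} (see also~\cite{Jaf}) for systems with several inputs. To our knowledge, the strongest earlier lower bound for deciding local controllability was NP-hardness~\cite{Son,Kaw}.

Several ideas used below come from earlier work. Reductions of Hilbert's tenth problem to analysis and to differential equations, with integers detected by zeros of the sine, go back to Richardson~\cite{Ric} and Adler~\cite{Adl}; see also~\cite{DL}. Forcing a constraint by the integral of its square, and the estimate behind Lemma~\ref{lm:peak}, go back to Liu and Sussmann~\cite{LS}. The use of iterated primitives to sharpen such a constraint is announced in~\cite{CLN}. The non-$C^2$ geodesic itself is taken from~\cite{CLN}; what we construct is an arithmetic switch that preserves or destroys its optimality. Our structures have large dimension and are not equiregular. We do not know whether Theorem~\ref{thm:face} remains true within the class of Carnot groups.

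\section{Polynomial structures and Diophantine equations}

\begin{definition}
A \emph{polynomial structure} on a Euclidean space is a finite family of polynomial vector fields that are linearly independent at every point and satisfy the H\"ormander condition. The fields are declared orthonormal, and $\Delta$ denotes their span. The structure is \emph{rational} if all coefficients are rational.
\end{definition}

Shortest paths are parametrized with constant speed. A \emph{geodesic} is a horizontal curve of constant speed whose sufficiently short arcs are shortest paths. Normal shortest paths of a polynomial structure are analytic. We rely on four known results.

\begin{itemize}
\item[(F1)] \emph{Goh condition} \cite{AS}, \cite[Chapter~12]{ABB}. Along a shortest path that is not normal there is a nowhere vanishing covector annihilating $\Delta+[\Delta,\Delta]$.

\item[(F2)] \emph{Nagano's theorem} \cite{Nag}. For a family of analytic vector fields, the dimension of the span of all iterated brackets is constant along each integral curve of each field of the family.

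\item[(F3)] \emph{A non-$C^2$ shortest path} \cite[Theorem~1]{CLN}. For the orthonormal frame $\partial_x$, $\partial_y+x\partial_z+(z-\frac25xy)^2\partial_w$ on $\R^4$, the curve $(t\sqrt{|t|},t,\frac25|t|^{5/2},0)$, $|t|\le10^{-8}$, minimizes length. Its arc length parametrization is not $C^2$ near $t=0$.

\item[(F4)] \emph{The Davis--Putnam--Robinson--Matiyasevich theorem} \cite{Mat}. For every recursively enumerable set $S\subset\Z^j$ there is a polynomial $P(\nu,n)$ with integer coefficients such that $\nu\in S$ if and only if $P(\nu,\cdot)$ has an integer zero. In particular, no algorithm decides whether a polynomial with integer coefficients has an integer zero.
\end{itemize}

The two fields in (F3) are homogeneous for the weights $(1,1,2,5)$, so they generate a nilpotent Lie algebra of step at most $5$. Let $\mathbb F$ be the free Carnot group of rank $2$ and step $5$. Two controls with the same end point in $\mathbb F$ have the same end point in $\R^4$. Hence the control from (F3) defines a shortest path in $\mathbb F$ that is not $C^2$. Taking a subarc and translating it, we get arbitrarily short such paths starting at the identity.

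\begin{definition}
A real polynomial $P$ in $k$ variables is \emph{solvable} if it has a zero in $\Z^k$. It is \emph{separated} if there is $c>0$ such that $|P(n)|\ge c(1+|n|)^{-2}$ for all $n\in\Z^k$.
\end{definition}

A polynomial with integer coefficients has exactly one of these two properties.

\section{The main result}\label{sec:main}

Let $\G$ be a Carnot group, written in exponential coordinates. Let $P$ be a real polynomial in $k$ variables of degree at most $d$, where $d\ge1$. For a horizontal curve $\Gamma$ of unit speed in $\G$ put
\[
\hat\Gamma(t)=(\Gamma(t),t,0)\in\G\times\R\times\R^{D}.
\]

\begin{theorem}\label{thm:main}
There is a polynomial structure $\M_P$ on $\G\times\R\times\R^{D}$, for some $D$, in which all curves $\hat\Gamma$ are horizontal and the following holds.
\begin{itemize}
\item[\cs] If $P$ is solvable, then every shortest path of $\M_P$ is normal. Moreover, $\hat\Gamma$ is not a shortest path unless the control of $\Gamma$ is constant.
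\item[\cu] If $P$ is separated, then there is $T_0>0$ such that $\hat\Gamma$ is a shortest path of $\M_P$ for every unit speed shortest path $\Gamma:[0;T]\to\G$ that starts at the identity and has $T\le T_0$.
\end{itemize}
The frame of $\M_P$ is given by explicit formulas. For fixed $\G$, $k$, and $d$, the number $D$ is fixed and the frame depends polynomially on the coefficients of $P$. If $\G$ is free and $P$ has integer coefficients, then $\M_P$ is rational.
\end{theorem}

The arithmetic enters through one integral functional. Let $\Xi$ be the real vector space with coordinates
\[
\xi=(e,\,r,\,b_0,\ldots,b_k,\,\zeta_0,\ldots,\zeta_k,\,\psi_1,\ldots,\psi_k),
\]
where the $\zeta_j$ are complex and the others are real. Put $\sigma=\im\zeta_0$ and $\chi=\sigma+r^2$. Let $E(\xi,\xi')$ be the vector with components
\begin{equation}\label{eq:E}
\begin{gathered}
e',\qquad b_j',\qquad e\zeta_j'-\I b_j\zeta_j,\qquad |\zeta_j|^2-e^2\qquad(0\le j\le k),\\
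e\im\zeta_j-\sigma\psi_j\quad(1\le j\le k),\qquad b_0^d\,P(b_1/b_0,\ldots,b_k/b_0).
\end{gathered}
\end{equation}
Define the polynomial Lagrangian
\begin{equation}\label{eq:L}
L(\xi,\xi')=\chi^2|E|^2-\sigma^R,\qquad R=6d+31.
\end{equation}
The exponent $R$ is odd, so $L$ can be negative only where $\sigma>0$. There $\chi\ge\sigma$, and the first term forces $E$ to be small. The equations $E=0$ then say that $\sigma$ is one arch of a sine wave and that the $\im\zeta_j$ are its overtones. The variable $r$ allows the equations to be switched off where $\sigma\le0$.

\begin{theorem}\label{thm:integral}
The Lagrangian \eqref{eq:L} has the following properties.
\begin{itemize}
\item[\cs] Let $P(n)=0$, $n\in\Z^k$. For every open interval $J$ there are $c>0$ and functions $\xi_a\in C_0^\infty(J\to\Xi)$, $0\le a\le1$, such that $\|\xi_a\|_{C^j}\le C_ja$ for all $j$, their components satisfy $b_j\equiv n_jb_0$, and
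\[
\int_JL(\xi_a,\xi_a')\,ds=-ca^{2R}.
\]
\item[\cu] There are $h_0,C>0$, depending only on $P$ and $d$, with the following property. Let $I$ be a segment of length at most $1$, and let $\xi\in W^2_\infty(I\to\Xi)$. Suppose that all real components of $\xi,\xi',\xi''$ are bounded by $1$, that $h=\max_I\sigma\le h_0$, and that
\begin{equation}\label{eq:negative}
\int_IL(\xi,\xi')\,ds<-\max\{0,\ \max\nolimits_{\partial I}\sigma\}.
\end{equation}
Then $h>0$, and there is $n\in\Z^k$ such that, at a maximum point of $\sigma$,
\begin{equation}\label{eq:near}
|b_0|\ge h/2,\qquad |b_j/b_0-n_j|\le1/4,\qquad |P(n)|\le Ch^3.
\end{equation}
\end{itemize}
\end{theorem}

Note that \eqref{eq:near} gives $|n_j|\le2/h+1/4$. We may therefore choose $h_0$ so small that the following holds: if $P$ has integer coefficients, then $P(n)=0$ in \eqref{eq:near}; and \emph{if $P$ is separated, then \eqref{eq:negative} never occurs}. Theorems~\ref{thm:main} and~\ref{thm:integral} are proved in Section~\ref{sec:proof}.

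\section{Corollaries on geodesics and on local controllability}\label{sec:cor}

\begin{proof}[Proof of Theorem~\ref{thm:face}]
Take $\G=\mathbb F$ and let $P$ have integer coefficients. The rational structure $\M_P$ is computable from $P$. If $P$ has an integer zero, then all shortest paths are normal, and so all geodesics are analytic. Otherwise $P$ is separated. By (F3) and item \cu{} of Theorem~\ref{thm:main}, some shortest path of $\M_P$ is not $C^2$, and such a path is strictly abnormal. An algorithm for any of the questions in the theorem would thus contradict (F4).
\end{proof}

The phenomenon occurs already in a fixed dimension and degree. It also excludes criteria that consist of finitely many polynomial inequalities on the coefficients, whether or not these can be computed.

\begin{corollary}[on one-parameter families]
There are families of polynomial structures $\M^\nu$, each on a fixed space and depending polynomially on $\nu\in\R$, of the following two kinds.
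\begin{enumerate}
\item Given a recursively enumerable set $S\subset\Z$, all geodesics of $\M^\nu$ are analytic for $\nu\in S$, and some geodesic is not $C^2$ for $\nu\in\Z\setminus S$.
\item All geodesics of $\M^\nu$ are analytic for a dense set of $\nu$, and some geodesic is not $C^2$ for almost every $\nu$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $\G=\mathbb F$. For the first family use the polynomial $P(\nu,\cdot)$ from (F4). For the second use $P=n_1-\nu(2n_2+1)$. It is solvable when $\nu$ is a fraction with odd denominator, and it is separated for almost every $\nu$ by the Borel--Cantelli lemma.
\end{proof}

The class $C^2$ plays no special role. Let $\mathcal C$ be one of the classes $C^j$, $C^{j,\alpha}$, $C^\infty$, or the class of curves with velocity locally in a given Besov space $B^\alpha_{p,\infty}$, $0<\alpha<1$.

\begin{corollary}[on other regularity classes]
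Either all geodesics of all Carnot groups belong to $\mathcal C$, or no algorithm decides whether all geodesics of a rational polynomial structure belong to $\mathcal C$.
\end{corollary}

\begin{proof}
Suppose that a Carnot geodesic is not in $\mathcal C$. The class is local, so arbitrarily short minimizing arcs of it are not in $\mathcal C$. Their lifts to a free Carnot group $\G$ are shortest paths and are not in $\mathcal C$ either. Repeat the proof of Theorem~\ref{thm:face} with this group.
\end{proof}

Optimality is undecidable even for a very simple curve. The next statement does not use (F3).

\begin{corollary}[on optimality conditions]
Let $\Gamma$ be the horizontal lift of a unit circle to the Heisenberg group, starting at the identity. No algorithm decides, given a polynomial $P$ with integer coefficients, whether the analytic curve $\hat\Gamma$ has a minimizing initial arc in $\M_P$.
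\end{corollary}

\begin{proof}
Short arcs of $\Gamma$ are shortest paths, and its control is not constant on any interval. By Theorem~\ref{thm:main}, $\hat\Gamma$ has a minimizing initial arc exactly when $P$ has no integer zero.
\end{proof}

We turn to control systems $\dot X=f_0(X)+\sum u_if_i(X)$ with $|u_i|\le1$ and $f_0(0)=0$. Let $\mathcal R(T)$ be the set attainable from $0$ in time $T$. The system is \emph{small-time locally controllable} (STLC) if $0$ is an interior point of $\mathcal R(T)$ for every $T>0$. Agrachev~\cite{Agr} asked two questions about analytic STLC systems. Does $\mathcal R(T)$ contain a ball of radius $T^N$ around $0$, for some $N$ and all small $T$? Is there $N$ such that every system with the same $N$-jet at $0$ is STLC? Jafarpour~\cite{Jaf} showed that the first property implies the second. Both can fail.

\begin{theorem}[on local controllability]\label{thm:stlc}
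Consider systems whose fields are polynomial with rational coefficients.
\begin{enumerate}
\item No algorithm decides whether such a system is STLC.
\item There is such a system that is STLC, although for small $T$ the set $\mathcal R(T)$ does not contain the ball of radius $4\cdot2^{-1/(4T^2)}$ around $0$. For every $N$, a polynomial change of $f_0$ with zero $N$-jet at the origin destroys its local controllability.
\end{enumerate}
\end{theorem}

\begin{proof}
1. For $P$ with integer coefficients consider the system
\[
\xi''=u,\qquad z'=L(\xi,\xi'),
\]
with state $(\xi,\xi',z)$. Call a trajectory a \emph{loop} if it starts at the origin and ends on the $z$-axis. If $P$ has no integer zero, then loops of small duration end at $z\ge0$ by Theorem~\ref{thm:integral}, and the system is not STLC.

Let $P$ have an integer zero. Loops of duration $T/2$ reach all small negative values of $z$ by item \cs{} of Theorem~\ref{thm:integral}. They also reach all small positive values: take a small test function $r$, put $\zeta_0=-\I r^2$ and all other components zero, so that $L=r^{2R}$. During the remaining time $T/2$ the linear part $(\xi,\xi')$ can be steered to any small target $y$ with a control of size $O(|y|)$. This changes $z$ by an amount $O(|y|)$ that does not depend on $z$. Hence the system is STLC, and (F4) applies.

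2. By (F4) there is a polynomial $P$ with integer coefficients whose integer zeros, projected to the first two coordinates, form the set $\{(n_1,2^{n_1}):n_1\ge1\}$. Consider
\begin{equation}\label{eq:system}
\xi''=u,\qquad\mu''=u_0,\qquad z'=L(\xi,\xi')+\chi^2(\mu b_1-b_0)^2.
\end{equation}
Given $T$, fix an interval $J\Subset(0;T/2)$ and $\theta\in C_0^\infty(0;T/2)$ equal to $1$ on $J$. Choose a zero $n$ of $P$ with $n_1\ge\max|\theta''|$. For $\mu=\theta/n_1$ and $\xi=\xi_a$ the added term vanishes, so loops reach all small negative values of $z$. The rest of the argument of item 1 is unchanged, with $\mu$ included in the linear part. Thus \eqref{eq:system} is STLC.

Now take a loop of \eqref{eq:system} of small duration $T$ that ends at $z<0$. Then $\int L<0$, and Theorem~\ref{thm:integral} gives a zero $n$ of $P$ satisfying \eqref{eq:near} at a maximum point $s_*$ of $\sigma$. From $2^{n_1}=n_2\le2/h+1/4$ we get $h\le3\cdot2^{-n_1}$.

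We claim that $|\mu(s_*)|\ge1/(4n_1)$. Otherwise $|\mu b_1-b_0|\ge h/4$ and $\chi\ge h$ at $s_*$. Both functions are Lipschitz with an absolute constant, and $T\ge h$. So the added term in \eqref{eq:system} contributes at least $ch^5>h^R$, which contradicts $z<0$. Since $|\mu|\le T^2$, the claim gives
\[
n_1\ge\frac1{4T^2},\qquad z\ge-h^R\ge-3\cdot2^{-n_1}\ge-3\cdot2^{-1/(4T^2)}.
\]
This proves the statement about $\mathcal R(T)$.

Finally, add $\mu^{2N}$, $N\ge1$, to the last equation of \eqref{eq:system}. A loop of the new system with negative end value is also such a loop for \eqref{eq:system}, so the above estimates hold for it. But $|\mu'|\le1$, and therefore
\[
\int\mu^{2N}\ge\frac{(4n_1)^{-2N-1}}{2N+1}>3\cdot2^{-n_1}
\]
when $T$ is small. The end value is then positive, a contradiction. The new system is not STLC.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:integral}}\label{sec:proof}

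\textit{Outline of the proof.} In Section~\ref{sub:integral} we prove Theorem~\ref{thm:integral}. In Section~\ref{sub:construction} we construct $\M_P$. It contains a device that can displace the end point in $\G$, but only at the price of making the integral of $L$ negative. Section~\ref{sub:solvable} treats solvable $P$. There a displacement of size $\varepsilon$ costs only $O(\varepsilon^2)$ in length, and this destroys all strictly abnormal shortest paths. For separated $P$ the main difficulty is that a horizontal curve may move backwards in the variable $s$. Section~\ref{sub:lemmas} contains two lemmas that control such motion. In Section~\ref{sub:separated} we use them to show that the device gains less than it costs.

\subsection{The integral functional}\label{sub:integral}

\begin{proof}[Proof of item \cs{} of Theorem~\ref{thm:integral}]
Choose $[s_1;s_2]\subset J$. Put $\omega=\pi/(s_2-s_1)$, $n_0=1$, $\vartheta=\omega(s-s_1)$, and
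\[
e=1,\qquad b_j=n_j\omega,\qquad\zeta_j=\exp(\I n_j\vartheta),\qquad\psi_j=\frac{\sin n_j\vartheta}{\sin\vartheta}.
\]
These functions are smooth, they satisfy $E=0$, and $\sigma=\sin\vartheta$.

Let $J_1\Subset J_2\Subset J$ be small open neighborhoods of $[s_1;s_2]$, so that $\sin\vartheta<0$ on $J_2\setminus[s_1;s_2]$. Take a cutoff $\theta\in C_0^\infty(J_2)$, $0\le\theta\le1$, equal to $1$ on $J_1$. Take also a smooth $\theta_1$ that vanishes near $[s_1;s_2]$ and equals $1$ outside $J_1$. To define $\xi_a$, multiply all the functions above by $a^2\theta^2$ and put
\[
r=a\,\theta\,\theta_1\sqrt{|\sin\vartheta|}.
\]
This function is smooth. Each component of $E$ is homogeneous and does not involve $r$, so $E=0$ on $J_1$. Outside $J_1$ we have $\chi=0$. Hence
\[
\int L=-\int\sigma^R=-a^{2R}\int\theta^{2R}\sin^R\vartheta\,ds,
\]
and the last integral is positive if $J_2$ is close enough to $[s_1;s_2]$.
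\end{proof}

\begin{proof}[Proof of item \cu{} of Theorem~\ref{thm:integral}]
All constants depend only on $P$ and $d$, and $h_0$ is taken small. If $h\le0$, then $L\ge0$; so $h>0$. Put $\varepsilon=h^{d+5}$. Since $\int_I\sigma^R\le h^R\le\varepsilon$, inequality \eqref{eq:negative} implies $\sigma<\varepsilon$ on $\partial I$. Let $s_*$ be a maximum point of $\sigma$, and let $[s_1;s_2]$ be the closure of the component of $\{\sigma>\varepsilon\}$ containing it. Then $\sigma(s_1)=\sigma(s_2)=\varepsilon$, and $\ell=s_2-s_1$ satisfies $h\le\ell\le1$.

First, $|E|\le\varepsilon$ on $[s_1;s_2]$. Indeed, $E$ is Lipschitz in $s$. If the bound failed, we would have $|E|\ge\varepsilon/2$ and $\chi\ge\varepsilon$ on an interval of length $c\varepsilon$. This would give $\int\chi^2|E|^2\ge c\varepsilon^5>h^R$, contrary to \eqref{eq:negative}.

Let $e_*$ and $b_{j*}$ be the values at $s_*$, and put $\omega_j=b_{j*}/e_*$. We have $e_*^2\ge h^2-\varepsilon$, so $|e_*|\ge h/2$ and $|\omega_j|\le2/h$. On $[s_1;s_2]$ the functions $e$ and $b_j$ differ from these values by at most $\varepsilon$. Thus \eqref{eq:E} gives
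\[
\zeta_j'=\I\omega_j\zeta_j+O(\varepsilon/h),\qquad|\zeta_j|=|e_*|+O(\varepsilon/h),\qquad\im\zeta_j=O(\varepsilon/h)\ \text{ at }s_1\text{ and }s_2.
\]
In particular $\zeta_j(s_1)=\pm|e_*|+O(\varepsilon/h)$. Integrating the first relation, we obtain
\begin{equation}\label{eq:sine}
\im\zeta_j(s)=\pm|e_*|\sin\omega_j(s-s_1)+O(\varepsilon/h),\qquad s\in[s_1;s_2].
\end{equation}
At $s=s_2$ this yields integers $m_j=O(1/h)$ with
\[
\omega_j\ell=\pi m_j+O(\varepsilon/h^2).
\]

Consider \eqref{eq:sine} for $j=0$. If $m_0=0$, then $h=\sigma(s_*)=O(\varepsilon/h^2)$, which is false. If $|m_0|\ge2$, then $\sigma$ takes a negative value on $[s_1;s_2]$, which is also false. So $m_0=\pm1$. Consequently $|\omega_0|\ge1$ and $|b_{0*}|\ge h/2$. For the integers $n_j=m_j/m_0$ we get
\[
b_{j*}/b_{0*}=\omega_j/\omega_0=n_j+O(\varepsilon/h^3).
\]
The last component of $E$ gives $P(b_{1*}/b_{0*},\ldots,b_{k*}/b_{0*})=O(\varepsilon h^{-d})$. The gradient of $P$ is $O(h^{1-d})$ at points of size $O(1/h)$. Therefore $P(n)=O(\varepsilon h^{-d-2})=O(h^3)$, and \eqref{eq:near} is proved.
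\end{proof}

\subsection{Construction of the structure}\label{sub:construction}

Let $\G$ have step $m$ and Lie algebra $\g=\g_1\oplus\g'$, where $\g'=[\g,\g]$. Let $x=(x_1,\ldots,x_q)$ be the projection of $g\in\G$ to $\g_1$, written in an orthonormal basis. Fix a basis of $\g'$ (made of brackets of the generators if $\G$ is free), and use it to define a Euclidean norm. Put
\[
K=2m(2R+1)+2,\qquad N=2K+3.
\]
The coordinates on $\M_P$ are $g\in\G$, a \emph{clock} $s\in\R$, the variables
\[
Y^j=(\xi^j,\eta^j)\in\Xi\times\g',\qquad V^j=(V^j_1,\ldots,V^j_q)\in(\g')^q,\qquad z_j\in\R\qquad(0\le j\le K),
\]
and $z\in\R$, $w\in\R$, $v\in\R^p$, where $p$ is specified below. We start from the \emph{reduced system}
\begin{equation}\label{eq:reduced}
\begin{gathered}
dY^j=Y^{j+1}ds,\qquad dV^j_i=V^{j+1}_idx_i\qquad(0\le j<K),\\
dz=\big(L(\xi^0,\xi^1)+|\eta^0|^{2R}\big)ds,\qquad dz_j=|V^j|^2ds\qquad(0\le j\le K),\\
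dg=g\,dx+\beta g,\qquad\text{where}\quad\beta=\eta^0ds+\textstyle\sum_iV^0_i\,dx_i .
\end{gathered}
\end{equation}
In the last line $g\,dx$ is a left translate and $\beta g$ is a right translate. Since $\beta$ takes values in $\g'$, this equation is consistent with $x$ being the projection of $g$.

The coordinates $x$, $s$, and $u=(Y^K,V^K,w,v)$ are \emph{free}, and the others are \emph{dependent}. Let $p$ be the number of dependent coordinates. Let $D_1,\ldots,D_p$ be their coordinate vector fields, except that for the dependent coordinates of $\G$ we take the right-invariant fields of the basis of $\g'$.

System \eqref{eq:reduced} has a polynomial frame with one field for each free coordinate. The fields for $w$ and $v_i$ are $\partial_w$ and $\partial_{v_i}$. \emph{The frame of $\M_P$ is obtained from it by replacing $\partial_w$ with}
\[
W=\partial_w+|U|^{2N}\sum_{i=1}^pv_iD_i,\qquad\text{where}\quad U=(w,Y^0,\ldots,Y^K,V^0,\ldots,V^K).
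\]
The length of a horizontal curve is the Euclidean length of its projection to the free coordinates. Curves with constant $w$ are horizontal exactly when they satisfy \eqref{eq:reduced}. In particular, all curves $\hat\Gamma$ are horizontal.

Since $[\partial_{v_i},W]=|U|^{2N}D_i$, we have
\begin{equation}\label{eq:steptwo}
\Delta+[\Delta,\Delta]=T\M_P\qquad\text{wherever }U\ne0.
\end{equation}
Every integral curve of $W$ contains points with $w\ne0$. By (F2), the H\"ormander condition holds everywhere. The assertions of Theorem~\ref{thm:main} about the form of the frame are clear from the formulas.

Along a horizontal curve, $\dot g=g\dot x+\tilde\beta g$. Here $\tilde\beta(t)\in\g'$ is the value of $\beta$ on the velocity plus the $\g'$-part of $|U|^{2N}v\dot w$. Therefore
\begin{equation}\label{eq:factor}
g(t)=\tilde g(t)\,g(0)\,g_x(t),
\end{equation}
where $g_x$ is the horizontal curve in $\G$ with control $\dot x$, the curve $\tilde g$ solves $\dot{\tilde g}=\tilde\beta\tilde g$, and both start at the identity.

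\subsection{The solvable case}\label{sub:solvable}

\begin{proposition}\label{prop:straight}
Let $P$ be solvable, and let $\gamma:[0;1]\to\M_P$ be a shortest path along which $U\equiv0$. Then $\Pi=(x,s,v)$ is an affine function of time along $\gamma$.
\end{proposition}

\begin{proof}
Along $\gamma$ the coordinates $z$ and $z_j$ are constant, $\tilde\beta=0$, and $|\dot\Pi|$ equals the length $l$ of $\gamma$. Suppose that $\Pi$ is not affine. Then $|\Pi(1)-\Pi(0)|=l-c$ with $c>0$. Let $\bar\Pi$ be the affine function with the same end values, and put
\[
\Pi_\varepsilon=(x_\varepsilon,s_\varepsilon,v_\varepsilon)=(1-\varepsilon)\Pi+\varepsilon\bar\Pi.
\]
For small $\varepsilon>0$ we have $\int|\dot\Pi_\varepsilon|\le l-c\varepsilon$ and $|\dot\Pi_\varepsilon|\ge l/2$. The curves $x$ and $x_\varepsilon$ have the same end points, so
\[
g(1)=\exp(Z)\,g(0)\,g_{x_\varepsilon}(1)\qquad\text{with}\quad Z\in\g',\quad|Z|\le C\varepsilon.
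\]
We complete $\Pi_\varepsilon$ to a horizontal curve with $w\equiv0$ and the same end points as $\gamma$. By \eqref{eq:factor}, we need $\tilde g(1)=\exp Z$, while $Y^j$, $V^j$, $z$, and $z_j$ must return to their initial values. There are three cases.

\emph{The clock $s$ is not constant.} Fix $t_0<t_1$ with $s(t_0)\ne s(t_1)$. Fix an open interval $J$ whose closure lies strictly between these two values. For small $\varepsilon$ it also lies between $s_\varepsilon(t_0)$ and $s_\varepsilon(t_1)$. Fix $\phi\in C_0^\infty(J)$ with $\int_{s(t_0)}^{s(t_1)}\phi=1$. Let $Y=(\xi_a,\phi Z)$, where $\xi_a$ is given by Theorem~\ref{thm:integral} and $a=O(|Z|)$ is chosen so that
\[
\int_J\big(L(\xi_a,\xi_a')+|\phi Z|^{2R}\big)ds=0.
\]
Put $Y^j(t)=Y^{(j)}(s_\varepsilon(t))$ on $[t_0;t_1]$ and $Y^j=0$ elsewhere, and keep all $V^j=0$. Then $z$ returns to its initial value, the $z_j$ are constant, and $\beta=\phi(s)Z\,ds$ on $[t_0;t_1]$. So $\tilde g(1)=\exp Z$.

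\emph{The clock is constant, but some $x_i$ is not.} Choose $t_0$, $t_1$, and $\phi$ in the same way for $x_i$. Put $V_i^j(t)=\phi^{(j)}(x_{\varepsilon,i}(t))Z$ on $[t_0;t_1]$, and let all other values of $V$ and $Y$ be zero. The coordinates $z$ and $z_j$ are constant because $ds=0$. Again $\tilde g(1)=\exp Z$.

\emph{Both $s$ and $x$ are constant.} Then $Z=0$, and we keep $U\equiv0$.

In every case the velocities of $Y^K$ and $V^K$ are $O(\varepsilon)$. Since $|\dot\Pi_\varepsilon|\ge l/2$, the length of the new curve is at most
\[
\int_0^1\sqrt{|\dot\Pi_\varepsilon|^2+C\varepsilon^2}\,dt\le l-c\varepsilon+C'\varepsilon^2.
\]
This is less than $l$ for small $\varepsilon$, a contradiction.
\end{proof}

\begin{proof}[Proof of item \cs{} of Theorem~\ref{thm:main}]
Suppose that a shortest path is not normal. By (F1) and \eqref{eq:steptwo}, it lies in $\{U=0\}$. By Proposition~\ref{prop:straight}, all its free coordinates are affine in time. It is then an integral curve of the horizontal gradient of a linear function of the free coordinates. This gradient has constant norm, so the curve is normal, a contradiction. The second assertion follows from Proposition~\ref{prop:straight}, because $\hat\Gamma$ lies in $\{U=0\}$.
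\end{proof}

\subsection{Two lemmas on an almost monotone clock}\label{sub:lemmas}

The first lemma will be applied to the variables $V^j$.

\begin{lemma}\label{lm:peak}
Let $s$ and $f$ be Lipschitz functions on $[0;T]$, and let $\Lambda,\delta>0$. Suppose that
\[
\int_0^T(\dot s-1)^2dt\le\delta,\qquad f(0)=0,\qquad|\dot f|\le\Lambda,\qquad\int_0^Tf^2\dot s\,dt\le\Lambda^2\delta^3.
\]
Then $|f|\le4\Lambda\delta$.
\end{lemma}

\begin{proof}
Put $F=\max|f|$ and $Q=\int f^2dt$. On the one hand, $Q\ge\Lambda^{-1}\int f^2|\dot f|\,dt\ge F^3/(3\Lambda)$. On the other hand, by the Cauchy--Schwarz inequality,
\[
Q=\int f^2\dot s\,dt+\int f^2(1-\dot s)\,dt\le\Lambda^2\delta^3+F\sqrt{\delta Q}\le\Lambda^2\delta^3+\tfrac12\delta F^2+\tfrac12Q.
\]
Hence $F^3\le6\Lambda^3\delta^3+3\Lambda\delta F^2$, which is impossible for $F>4\Lambda\delta$.
\end{proof}

The second lemma says that $Y^0$ and $Y^1$ are very close to a genuine function of $s$ and its derivative.

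\begin{lemma}\label{lm:straighten}
Let $I=[t_0;t_1]$ have length at most $1$, and let $s:I\to I$ be Lipschitz with $\int_I\max\{0,-\dot s\}\,dt\le\delta\le1$. Let $Y^K$ be continuous, and let $\dot Y^j=Y^{j+1}\dot s$ and $Y^j(t_0)=0$ for $j<K$. Put $B=\int_I|Y^K||\dot s|\,dt$. Then there is $\bar Y\in C^2(I)$ such that $|\bar Y|,|\bar Y'|,|\bar Y''|\le B$ and
\[
|Y^j(t)-\bar Y^{(j)}(s(t))|\le B\delta^{K-2},\qquad j=0,1,\quad t\in I.
\]
\end{lemma}

\begin{proof}
Differentiation shows that for $j<K$
\[
Y^j(t)=\int_{t_0}^t\frac{(s(t)-s(\tau))^{K-1-j}}{(K-1-j)!}\,Y^K(\tau)\,\dot s(\tau)\,d\tau .
\]
Writing $y_+=\max\{y,0\}$, define
\[
\bar Y(y)=\int_{t_0}^{t_1}\frac{(y-s(\tau))_+^{K-1}}{(K-1)!}\,Y^K(\tau)\,\dot s(\tau)\,d\tau .
\]
As $K\ge4$, this function is $C^2$ and satisfies the stated bounds. The integrals for $Y^j(t)$ and $\bar Y^{(j)}(s(t))$ differ only by the contribution of those $\tau<t$ with $s(\tau)>s(t)$ and those $\tau>t$ with $s(\tau)<s(t)$. For all such $\tau$ we have $|s(t)-s(\tau)|\le\delta$. So the difference is at most $B\delta^{K-1-j}$.
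\end{proof}

\subsection{The separated case}\label{sub:separated}

\begin{proof}[Proof of item \cu{} of Theorem~\ref{thm:main}]
The curve $\hat\Gamma$ starts at the origin and has length $\sqrt2\,T$. Let $\gamma$ be a horizontal curve with the same end points and no greater length. Parametrize it on $[0;T]$ with constant speed, which is at most $\sqrt2$. If $T_0$ is small, then $\gamma$ stays in the unit coordinate ball. The constants below depend only on $\M_P$, provided $T_0$ is small enough.

\medskip\noindent\emph{Step 1: the excess.} Put
\[
\delta=\int_0^T\big((\dot s-1)^2+|\dot u|^2\big)dt.
\]
Since $s(0)=0$ and $s(T)=T$, the energy of $\gamma$ is
\begin{equation}\label{eq:energy}
\int_0^T\big(|\dot x|^2+\dot s^2+|\dot u|^2\big)dt=\int_0^T|\dot x|^2dt+T+\delta\le2T.
\end{equation}
Hence $\delta\le T$, and
\begin{equation}\label{eq:gain}
\int_0^T|\dot x|\,dt\le\sqrt{T(T-\delta)}\le T-\delta/2,\qquad\int_0^T\max\{0,-\dot s\}\,dt\le\delta.
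\end{equation}
If $\delta=0$, then $U\equiv0$ and the projection of $\gamma$ to $\G$ is horizontal. By the minimality of $\Gamma$ we have $\int|\dot x|^2\ge T$, so \eqref{eq:energy} is an equality and $\gamma$ has length $\sqrt2\,T$. It remains to exclude the case $\delta>0$.

\medskip\noindent\emph{Step 2: passing to the reduced system.} In the unit ball $|\dot U|\le C|U|+|\dot u|$. By the Gr\"onwall inequality, $|U|\le C\sqrt\delta$, and so $|U|^{2N}\le C\delta^N$.

From now on, $Y^j$, $V^j$, $z$, and $z_j$ denote the solution of \eqref{eq:reduced} that starts at zero and has the same free coordinates as $\gamma$. The reduced system is triangular, so these functions differ from the corresponding coordinates of $\gamma$ by $O(\delta^N)$, uniformly in $t$. In particular,
\begin{equation}\label{eq:end}
Y^j(T),\ V^j(T),\ z(T),\ z_j(T)=O(\delta^N),\qquad|\tilde\beta|\le C\big(|\eta^0|+|V^0|+\delta^N\big).
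\end{equation}

\medskip\noindent\emph{Step 3: the estimate of $V^0$.} We show by descending induction on $j$ that $|V^j|\le C\delta^{K+1-j}$. The function $f=|V^j|$ is Lipschitz with constant $\Lambda=C\delta^{K-j}$. For $j=K$ this follows from the bound on the speed, and for $j<K$ from \eqref{eq:reduced} and the induction hypothesis. Since $N=2K+3$, we may enlarge $C$ so that
\[
\int_0^Tf^2\dot s\,dt=z_j(T)\le\Lambda^2\delta^3.
\]
Lemma~\ref{lm:peak} completes the induction step. Thus $|V^0|\le C\delta^{K+1}\le C\delta^{2m}$.

\medskip\noindent\emph{Step 4: the estimate of $\eta^0$.} Extend $s$ and $Y^K$ to $I=[-\delta;T+\delta]$ by $s(t)=t$ and $Y^K=0$ outside $[0;T]$. Extend $Y^j$, $j<K$, and $z$ by \eqref{eq:reduced}. On the added pieces they are $O(\delta^N)$. By \eqref{eq:gain}, the clock maps $I$ into itself, and it fixes the end points of $I$.

Lemma~\ref{lm:straighten} gives a function $\bar Y=(\bar\xi,\bar\eta)$ on $I$ with $C^2$ norm $O(\sqrt\delta)$ and with values $O(\delta^{K-2})$ on $\partial I$. Changing the variable of integration from $y$ to $t$ by $y=s(t)$, which does not require monotonicity, we get
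\[
\int_I\big(L(\bar\xi,\bar\xi')+|\bar\eta|^{2R}\big)dy=\int_I\big(L(\xi^0,\xi^1)+|\eta^0|^{2R}\big)\dot s\,dt+O(\delta^{K-2})=O(\delta^{K-2}).
\]
For small $T_0$ the function $\bar\xi$ satisfies the size assumptions of item \cu{} of Theorem~\ref{thm:integral}. Since $P$ is separated, \eqref{eq:negative} fails. This means that $\int_IL(\bar\xi,\bar\xi')\,dy\ge-C\delta^{K-2}$, and therefore
\[
\int_I|\bar\eta|^{2R}dy\le C\delta^{K-2}.
\]
As $|\bar\eta'|\le1$, it follows that
\[
\max_I|\bar\eta|^{2R+1}\le|\bar\eta(-\delta)|^{2R+1}+(2R+1)\int_I|\bar\eta|^{2R}dy\le C\delta^{K-2}.
\]
We have $K-2=2m(2R+1)$, so $|\bar\eta|\le C\delta^{2m}$. By Lemma~\ref{lm:straighten}, also $|\eta^0|\le C\delta^{2m}$.

\medskip\noindent\emph{Step 5: comparison of lengths in $\G$.} By \eqref{eq:end} and Steps 3 and 4, $|\tilde\beta|\le C\delta^{2m}$. Hence $|\log\tilde g(T)|\le C\delta^{2m}$. The group has step $m$, so by the ball-box estimate the Carnot distance from the identity to $\tilde g(T)$ is at most $C\delta^2$.

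By \eqref{eq:factor}, $\Gamma(T)=\tilde g(T)\,g_x(T)$, and this point is at distance $T$ from the identity. The triangle inequality, left invariance, and \eqref{eq:gain} give
\[
T\le C\delta^2+\int_0^T|\dot x|\,dt\le C\delta^2+T-\delta/2.
\]
This is impossible for $0<\delta\le T_0<1/(2C)$. Thus $\delta=0$, and $\hat\Gamma$ is a shortest path. Theorem~\ref{thm:main} is proved.
\end{proof}

\end{document}
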